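\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\sB}{\mathbf{B}}
\newcommand{\Term}{\mathrm{Term}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\mld}{mld}

\title[Diminished base loci and termination]{The fibres of the diminished base locus\\ and the termination of flips}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
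Lazi\'c and Xie deduced the termination of flips for generalised pairs with a minimal model from two hypotheses: a conjecture on the Nakayama--Zariski decomposition, and termination in lower dimensions. We remove the second hypothesis, so that their conjecture is equivalent to termination. Without the conjecture, we reduce termination over any base to termination in a dimension determined by the fibres of the diminished base locus. This gives unconditional results in all dimensions.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper is about the following question: if a projective log canonical generalised pair over $\C$ has a minimal model, does every Minimal Model Program (MMP) starting from it terminate? We sharpen the conditional answer of Lazi\'c and Xie \cite{LX25}, and we give an unconditional answer for two classes of generalised pairs of arbitrary dimension.

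\subsection*{Previous work}
We write \emph{g-pair} for a projective NQC generalised pair, and we consider the statement
\begin{center}
$\Term_d$: every sequence of flips of $\Q$-factorial klt g-pairs of dimension at most $d$ terminates.
\end{center}
Chen and Tsakanikas \cite{CT23} proved $\Term_3$. For \emph{rational} g-pairs, that is, when the boundary and the nef part are $\Q$-divisors, $\Term_4$ is a special case of \cite[Theorem 1.1]{OAI26b}. Pseudoeffective rational log canonical g-pairs have minimal models by \cite{OAI26a}.

In arbitrary dimension, Hashizume \cite{Has26} proved termination for klt pairs $(X,B)$ with $B$ or $K_X+B$ big, and Hu and Huang \cite{HH26} proved it for log canonical pairs whose boundary contains an ample divisor. Without bigness, the main tool is the inductive method of Birkar \cite{Bir07}. In the form given in \cite{CT23}, it derives termination for $n$-dimensional g-pairs with a minimal model from $\Term_{n-1}$. Tran \cite{Tra26} showed that $\Term_{n-1}$ also suffices when the maximal rationally connected fibration has a curve as its base, and settled rational g-pairs on uniruled fivefolds which are not rationally connected. Finally, Landi \cite{Lan26} proved the lower semicontinuity of minimal log discrepancies, one of the two conjectures from which Shokurov \cite{Sho04} derived termination.

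\subsection*{Balanced MMP}
An MMP with terms $(X_i,B_i+M_i)$, starting from a g-pair with a minimal model, is called \emph{balanced} in \cite{LX25} if for all $i$ the Nakayama--Zariski decomposition of $K_{X_i}+B_i+M_i$ has log canonical threshold zero with respect to $(X_i,B_i+M_i)$. By \cite[Proposition 1.1]{LX25}, the question above reduces to the balanced case. The following is \cite[Conjecture 1.2]{LX25}.

\begin{conj}\label{conj}
In any MMP of a pseudoeffective $\Q$-factorial dlt g-pair $(X,B+M)$, and for any log canonical centre $S\subseteq\sB_-(K_X+B+M)$, some step fails to be an isomorphism at the generic point of the strict transform of $S$.
\end{conj}

The main theorem of Lazi\'c and Xie \cite[Theorem 1.3]{LX25} says that a balanced sequence of flips in dimension $n$ terminates if it satisfies Conjecture~\ref{conj} \emph{and} if flips terminate for pseudoeffective $\Q$-factorial dlt g-pairs of dimension at most $n-1$. A short argument shows that the second hypothesis can be dropped.

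\begin{thm}\label{thm:A}
Let $(X,B+M)$ be a $\Q$-factorial dlt g-pair with a minimal model. Every balanced $(K_X+B+M)$-MMP which satisfies Conjecture~\ref{conj} terminates.

Consequently, for each $n$, Conjecture~\ref{conj} holds for all $n$-dimensional g-pairs with a minimal model if and only if every MMP of an $n$-dimensional $\Q$-factorial log canonical g-pair with a minimal model terminates.
\end{thm}

\subsection*{The main result}
The conjecture is therefore exactly as hard as termination. Our main result assumes neither the conjecture nor that the MMP is balanced, and the dimension $d$ in its inductive hypothesis can be much smaller than $n$. For a prime divisor $E$ over $X$, let $A(E)$ be its log discrepancy, and let $\sigma_E(D)$ be its coefficient in the negative part of the Nakayama--Zariski decomposition of the pullback of a pseudoeffective divisor $D$.

\begin{thm}\label{thm:B}
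Let $(X,B+M)$ be a $\Q$-factorial log canonical g-pair of dimension $n$, let $f\colon X\to T$ be a morphism to a projective variety, and let $d\geq0$ be an integer. Suppose that one of the following holds:
\begin{enumerate}[\rm(a)]
\item $(X,B+M)$ has a minimal model, and $A(E)>n-d-1$ for every $E$ with $\sigma_E(K_X+B+M)>0$ whose centre lies in a fibre of $f$;
\item $f$ is not constant, and $A(E)>n-d-1$ for every $E$ whose centre lies in a fibre of $f$.
\end{enumerate}
Then $\Term_d$ implies that every $(K_X+B+M)$-MMP over $T$ terminates. If $(X,B+M)$ is rational, then $\Term_d$ is needed only for rational g-pairs.

In particular, termination is unconditional if $d\leq3$, or if $d=4$ and $(X,B+M)$ is rational.
\end{thm}

For a klt g-pair the inequalities are automatic when $d=n-1$. Case (a) with $T$ a point is then the theorem of Chen and Tsakanikas, and case (b) contains the theorem of Tran over a curve. On a smooth variety with $B=M=0$, a log discrepancy is at least the codimension of the centre, and we obtain the following. We set $\sB_-(K_X)=X$ if $K_X$ is not pseudoeffective.

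\begin{cor}\label{cor:smooth}
Let $f\colon X\to T$ be a morphism of projective varieties, with $X$ smooth. If every fibre of $f$ meets $\sB_-(K_X)$ in dimension at most $4$, then every $K_X$-MMP over $T$ terminates. If moreover $T$ contains no rational curves, for instance if $f$ is the Albanese morphism, then every $K_X$-MMP terminates.
\end{cor}

There is no restriction here on $\dim X$, on $\kappa(X)$, or on the singularities of the fibres. The same method gives a log canonical version of Hashizume's theorem, in which the augmented base locus may contain log canonical centres.

\begin{thm}\label{thm:C}
Let $(X,B+M)$ be a log canonical g-pair with $K_X+B+M$ big. Assume that the log canonical centres contained in $\sB_+(K_X+B+M)$ have dimension at most $3$, or at most $4$ if the g-pair is rational. Then every $(K_X+B+M)$-MMP terminates.
\end{thm}

We do not prove Conjecture~\ref{conj} in general, so the question at the start of the paper is not settled here. Note also that Theorem~\ref{thm:B} imposes a condition on every fibre, not only on the general one.

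The proof of Theorem~\ref{thm:B} goes as follows. Birkar's method replaces an infinite MMP by an infinite MMP on a divisor of a dlt blowup. This gains one dimension, but loses all control of the fibres over $T$. We pass instead to a finite cover of a log canonical centre of $X_i$ itself, an idea taken from \cite[Sections 3 and 4]{HH26}. In order never to blow up, we allow g-pairs which are log canonical only near the flipping loci. The descent, carried out in Sections~\ref{sec:balance} and~\ref{sec:special}, can then be repeated without enlarging the fibres. It stops either over a point of $T$, or with infinitely many flips over isolated general points. In Section~\ref{sec:general} we exclude the latter by a topological argument. That argument, and the bound on the fibres along the original MMP, rest on Landi's theorem.

\section{Preliminaries}

We work over $\C$ and follow \cite{KM98}. Fibres are fibres over closed points.

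\subsection{Generalised pairs}
A g-pair $(X,B+M)$ consists of a normal projective variety $X$, an $\R$-divisor $B\geq0$, and the pushforward $M$ of a divisor $M'$ on a higher birational model, such that $K_X+B+M$ is $\R$-Cartier. The \emph{nef part} $M'$ is NQC, that is, a non-negative combination of nef Cartier divisors. We regard it as a b-divisor, with trace $M_Y$ on a model $Y$. We do not assume that g-pairs are log canonical. Log resolutions $h\colon Y\to X$ are chosen so that the nef part descends to $Y$. Writing
\begin{equation}\label{eq:crepant}
K_Y+\Delta+M_Y=h^*(K_X+B+M),
\end{equation}
we have $A(E)=1-\mult_E\Delta$. A \emph{log canonical centre} is the centre $V$ of a divisor $E$ with $A(E)=0$, such that the g-pair is log canonical at the generic point of $V$. There are finitely many of them.

We use the following known results.

\begin{enumerate}[(F1)]
\item \emph{ACC} \cite[Theorem 1.5]{BZ16}. Fix a dimension and a DCC set $I$. Consider log canonical g-pairs $(X,B+M)$, here allowed to be quasi-projective, and $\R$-Cartier divisors $N+P$, where $N\geq0$ and $P$ comes from a nef part $P'$. Suppose that the coefficients of $B$ and $N$ lie in $I$, and that $M'$ and $P'$ are combinations of nef Cartier divisors with coefficients in $I$. Then the finite log canonical thresholds of $N+P$ with respect to $(X,B+M)$ satisfy the ACC.

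\item \emph{Dlt blowups and adjunction.} Let $S$ be a divisor over $X$ with $A(S)=0$ whose centre is a log canonical centre. By \cite[Theorem 2.9]{FS23} and \cite[Lemma 2.8]{LX25}, there is a $\Q$-factorial model $Y\to X$ on which $K_X+B+M$ pulls back to $K_Y+\Gamma+\Gamma'+M_Y$. Here $(Y,\Gamma+M_Y)$ is dlt, $S\subseteq\lfloor\Gamma\rfloor$, each coefficient of $\Gamma$ is $1$ or a coefficient of $B$, and $\Gamma'\geq0$ lies over the non-log-canonical locus. Adjunction gives a g-pair $(S,B_S+M_S)$. Over the log canonical locus of $X$ it is log canonical, and there its coefficients lie in a DCC set depending only on $\dim X$ and the coefficients of $B$ and $M'$ \cite[Proposition 4.9]{BZ16}.

\item \emph{Canonical bundle formula.} Let $(S,B_S+M_S)$ be a g-pair and $g\colon S\to W$ a contraction with $K_S+B_S+M_S\sim_\R g^*L$. Assume that the g-pair is log canonical over the generic point of $W$. For a prime divisor $G$ over $W$, let $t_G$ be the log canonical threshold of the pullback of $G$ over the generic point of $G$, computed on a crepant model of $S$. Then there is a g-pair $(W,B_W+M_W)$ with $K_W+B_W+M_W\sim_\R L$ whose log discrepancies are the numbers $t_G$. It is rational if the data are. See \cite[Theorem 1.4]{Fil20} for the rational case and \cite[Section 11]{CHLX23} in general.
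\end{enumerate}

\subsection{Chains}
The following class of sequences is stable under the operations we need.

\begin{dfn}
A \emph{step} from a g-pair $(X,B+M)$ to a g-pair $(X^+,B^++M^+)$ with the same nef part is a diagram
\[
X\xrightarrow{\ \theta\ }Z\xleftarrow{\ \theta^+\ }X^+
\]
of birational morphisms of normal projective varieties, not both isomorphisms, with the following properties: $\theta^+$ is small, $B^+$ is the pushforward of $B$, and $-D$ and $D^+$ are ample over $Z$, where $D=K_X+B+M$ and $D^+=K_{X^+}+B^++M^+$. We denote by $C\subseteq Z$ the locus over which $\theta$ or $\theta^+$ is not an isomorphism, and by $F\subseteq X$ and $F^+\subseteq X^+$ its preimages.

A \emph{chain} is an infinite sequence of g-pairs $(X_i,B_i+M_i)$, $i\geq1$, joined by steps. We use the notation $D_i,\theta_i,Z_i,C_i,F_i,F_i^+$ accordingly. The chain is \emph{log canonical} or \emph{klt} if, for each $i$, the $i$-th g-pair is so \emph{in a neighbourhood of $F_i$}. It is \emph{over $T$} if there are compatible morphisms $Z_i\to T$; we then write $f_i\colon X_i\to T$.
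\end{dfn}

An infinite MMP of a log canonical g-pair is a log canonical chain. A step identifies the two g-pairs on $X\setminus F\simeq X^+\setminus F^+$. Along $F$ we have the following standard fact.

\begin{lem}\label{lem:negativity}
Let $p$ and $q$ be the projections from the normalised graph of a step to $X$ and $X^+$. Then $R=p^*D-q^*D^+$ is effective, and its support is the preimage of $C$. Hence log discrepancies do not decrease, and they increase precisely for the divisors centred in $F$.
\end{lem}

\begin{proof}
The divisor $R$ is exceptional over $Z$, and $-R$ is ample over $Z$, so $R\geq0$ by the negativity lemma. It vanishes over $Z\setminus C$. The fibres over points of $C$ are connected and of positive dimension. They are therefore covered by curves on which $R$ is negative, and lie in $\Supp R$.
\end{proof}

\begin{lem}\label{lem:lift}
Consider a klt chain of dimension $n$.
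\begin{enumerate}[\rm(a)]
\item $\Term_n$ fails. If the chain is rational, then it fails for rational g-pairs.
\item If $(X_1,B_1+M_1)$ is log canonical, then $D_1$ is not big.
\end{enumerate}
\end{lem}

\begin{proof}
Let $U_i\subseteq X_i$ be the klt locus. It contains $F_i$, and by Lemma~\ref{lem:negativity} the sets $U_i$ and $U_{i+1}$ are the preimages of the same open set $Z_i^\circ\supseteq C_i$.

Take a log resolution $h_1\colon Y_1\to X_1$, with $\Delta$ as in \eqref{eq:crepant}, and a small rational $\varepsilon>0$. Define $\Gamma_1$ by giving coefficient $1-\varepsilon$ to the exceptional prime divisors and to the components of $\Delta$ of coefficient at least $1$, and keeping the other coefficients of $\Delta$. Then for $i=1$ we have:
\begin{itemize}
\item[$(*)$] $(Y_i,\Gamma_i+M_{Y_i})$ is $\Q$-factorial and klt, and there is a birational morphism $h_i\colon Y_i\to X_i$ such that, over $U_i$, the divisor $G_i=K_{Y_i}+\Gamma_i+M_{Y_i}-h_i^*D_i$ is effective and exceptional.
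\end{itemize}

Assume $(*)$ for $i$. Then $K_{Y_i}+\Gamma_i+M_{Y_i}$ is not nef over $Z_i$. Otherwise $G_i$ would vanish over $U_i$ by the negativity lemma, so that $D_i$ would be nef over $Z_i^\circ$; then $\theta_i$, and hence $\theta_i^+$, would be isomorphisms. Since $Y_i\to Z_i$ is birational, an MMP with scaling over $Z_i$ ends with a minimal model $(Y_{i+1},\Gamma_{i+1}+M_{Y_{i+1}})$ over $Z_i$ \cite[Lemma 4.4]{BZ16}. Over $Z_i^\circ$, the variety $X_{i+1}$ is the log canonical model of $(Y_i,\Gamma_i+M_{Y_i})$, by $(*)$ and Lemma~\ref{lem:negativity}. So $Y_{i+1}\dashrightarrow X_{i+1}$ is a crepant morphism over $Z_i^\circ$. It is also a morphism over $Z_i\setminus C_i$, where $X_{i+1}\simeq Z_i$. This gives $(*)$ for $i+1$.

We obtain an infinite MMP of $(Y_1,\Gamma_1+M_{Y_1})$. Only finitely many of its steps are divisorial, which proves (a).

Suppose that $(X_1,B_1+M_1)$ is log canonical and $D_1$ is big. Since $\Gamma_1\geq\Delta-\varepsilon\Delta^{=1}$, for small $\varepsilon$ we have $K_{Y_1}+\Gamma_1+M_{Y_1}\sim_\R H+G$ with $H$ ample and $G\geq0$. For small $\delta>0$, add to $\Gamma_1+\delta G$ a general effective representative of the ample divisor $M_{Y_1}+\delta H$. This gives a klt pair $(Y_1,\Xi)$ with $K_{Y_1}+\Xi\sim_\R(1+\delta)(H+G)$, which has an infinite MMP. But every MMP of a projective klt pair with big log canonical divisor terminates \cite[Theorem 1.1]{Has26}. This proves (b).
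\end{proof}

\subsection{Nakayama--Zariski decomposition}\label{subsec:NZ}
Consider an MMP of a $\Q$-factorial log canonical g-pair $(X_1,B_1+M_1)$ with a minimal model. On a sufficiently high resolution $h\colon Y\to X_i$ we have
\[
h^*D_i=P_Y+\sum_E\sigma_E(D_i)E,
\]
where $P_Y$ is NQC and defines a b-divisor independent of $i$; see \cite[Lemma 2.15]{LX25} and its proof. It is the pullback of the adjoint divisor of a minimal model, so it is a $\Q$-divisor if the g-pair is rational. Pushing forward gives the Nakayama--Zariski decomposition $D_i=P_i+N_i$. Writing $A_i$ for log discrepancies on $X_i$, we get
\begin{equation}\label{eq:sigma}
\sigma_E(D_i)-\sigma_E(D_{i+1})=A_{i+1}(E)-A_i(E)\geq0.
\end{equation}
If $\sigma_E(D_i)>0$, then the centre of $E$ lies in $\sB_-(D_i)$ by \cite[Lemmas 2.17 and 2.18]{LX25}.

We will use this decomposition and pullbacks of divisors from $T$ in the same way.

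\begin{dfn}
An \emph{auxiliary boundary} for a chain consists of the pushforwards $N_i$ of a divisor $N_1\geq0$ and the traces $P_i$ of a fixed NQC b-divisor, such that every $N_i+P_i$ is $\R$-Cartier, and $-(N_i+P_i)$ and $N_{i+1}+P_{i+1}$ are nef over $Z_i$.
\end{dfn}

For each $t\geq0$, the g-pairs
\begin{equation}\label{eq:tchain}
\big(X_i,(B_i+tN_i)+(M_i+tP_i)\big)
\end{equation}
then form a chain with the same morphisms. Their log discrepancies are $A_i(E)-t\nu_i(E)$, where $\nu_i(E)$ is the coefficient of $E$ in $h^*(N_i+P_i)-P_Y$ on a high resolution $h\colon Y\to X_i$. By the negativity lemma \cite[Lemma 3.39]{KM98}, this divisor is effective and its support is the preimage of a closed set $\Sigma_i\subsetneq X_i$, which we call the \emph{support} of the auxiliary boundary. Thus $\nu_i(E)>0$ if and only if $E$ is centred in $\Sigma_i$. The sets $\Sigma_i$ and $\Sigma_{i+1}$ agree on $X_i\setminus F_i\simeq X_{i+1}\setminus F_i^+$.

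For the Nakayama--Zariski decomposition we have $\nu_i(E)=\sigma_E(D_i)$. In this case $F_i\subseteq\Sigma_i$, by \eqref{eq:sigma} and Lemma~\ref{lem:negativity}.

\subsection{Minimal log discrepancies}
For a subvariety $V\subsetneq X$ meeting the klt locus of a g-pair, let $\mld(V)$ be the infimum of $A(E)$ over all $E$ with centre $V$. In the notation of \eqref{eq:crepant}, it is the minimum of $\codim y-\mult_y\Delta$ over the scheme points $y\in Y$ above the generic point of $V$. So it is attained and takes finitely many values. As in \cite{Amb99}, it also follows that
\begin{equation}\label{eq:generic}
\mld(x)=\mld(V)+\dim V\quad\text{for a general closed point }x\in V.
\end{equation}

We use Landi's theorem \cite[Theorem 1.1]{Lan26} in this form: \emph{for a usual klt pair with rational boundary, $x\mapsto\mld(x)$ is lower semicontinuous on closed points}. In particular $\mld(x)\leq\dim X$.

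\begin{lem}\label{lem:mld}
Let $(X,B+M)$ be a g-pair.
\begin{enumerate}[\rm(a)]
\item The function $\mld$ is lower semicontinuous on the closed points of the klt locus.
\item If the g-pair is log canonical, then every subvariety $V\subsetneq X$ is the centre of a divisor $E$ with $A(E)\leq\codim V$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Restrict to an affine open subset of the klt locus. Choose a log resolution $h\colon Y\to X$ and a divisor $G\geq0$ such that $-G$ is $h$-ample and $\Supp\Delta\cup\Supp G$ has simple normal crossings. For $\varepsilon>0$, the divisor $-(K_Y+\Delta+\varepsilon G)\equiv_X M_Y-\varepsilon G$ is $h$-ample. Increase the coefficients of $\Delta+\varepsilon G$ slightly to make them rational, and add a general ample $\Q$-divisor with small coefficients. This gives a $\Q$-divisor $\Delta'\geq\Delta$ with simple normal crossing support and $K_Y+\Delta'\sim_\Q0$.

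Given $0<\eta<1$, we can arrange that $\Delta+\eta^{-1}(\Delta'-\Delta)$ has coefficients at most $1$. Then $(X,h_*\Delta')$ is a klt pair with rational boundary, and its log discrepancies lie between $(1-\eta)A(E)$ and $A(E)$. Hence $\mld$ is a uniform limit of lower semicontinuous functions.

(b) Take a $\Q$-factorial dlt blowup $Y\to X$ and a subvariety $V'\subseteq Y$ mapping onto $V$. The pair $(Y,0)$ is klt. By Landi's theorem and \eqref{eq:generic}, some $E$ with centre $V'$ has log discrepancy at most $\codim V'\leq\codim V$ with respect to $(Y,0)$. Adding a boundary and a nef part does not increase log discrepancies.
\end{proof}

\section{On Conjecture~\ref{conj}}

The point of this section is that a g-pair has only finitely many log canonical centres, whereas a balanced MMP provides one in the diminished base locus at every step.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Suppose that a balanced MMP starting from $X_1=X$ is infinite. For each $i$ the threshold of $N_i+P_i$ is zero. Computing it on a log resolution, we find a divisor $E_i$ with $A_i(E_i)=0$ and $\sigma_{E_i}(D_i)>0$. By \eqref{eq:sigma},
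\[
0\leq A_1(E_i)\leq\dots\leq A_i(E_i)=0\qquad\text{and}\qquad\sigma_{E_i}(D_1)>0.
\]
So the centre $S_i$ of $E_i$ on $X_1$ is a log canonical centre contained in $\sB_-(D_1)$. By Lemma~\ref{lem:negativity}, the first $i-1$ steps are isomorphisms at the generic points of its strict transforms. Some centre $S$ equals $S_i$ for infinitely many $i$. Then every step is an isomorphism at the generic point of the strict transform of $S$, so this MMP violates Conjecture~\ref{conj}.

For the second statement, termination implies the conjecture by \cite[Corollary 3.5]{LX25}. Conversely, by \cite[Proposition 1.1]{LX25}, an infinite MMP of a log canonical g-pair with a minimal model gives an infinite balanced MMP of a $\Q$-factorial dlt g-pair of the same dimension with a minimal model. We have just shown that the latter violates the conjecture.
\end{proof}

\section{Balancing along the flipping loci}\label{sec:balance}

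In this section we add as much of an auxiliary boundary as the flipping loci allow. The use of the ACC follows \cite{Bir07}, but we take thresholds only along the sets $F_i$.

\begin{prop}\label{prop:threshold}
Consider a log canonical chain and an auxiliary boundary whose support $\Sigma_i$ meets $F_i$ for infinitely many $i$. Then there is $t\geq0$, rational if all the data are, such that after discarding finitely many terms:
\begin{enumerate}[\rm(a)]
\item the chain \eqref{eq:tchain} is log canonical;
\item for infinitely many $i$, the set $F_i$ meets a log canonical centre of \eqref{eq:tchain} contained in $\Sigma_i$.
\end{enumerate}
\end{prop}

\begin{proof}
For $x$ in the log canonical locus of $X_i$, let $\tau_i(x)\in[0,\infty]$ be the threshold of $N_i+P_i$ at $x$. It is the minimum of $A_i(E)/\nu_i(E)$ over the divisors $E$ on a fixed log resolution which satisfy $\nu_i(E)>0$ and whose centre contains $x$. Thus $\tau_i$ takes finitely many values, and it is finite exactly on $\Sigma_i$. Put
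\[
t_i=\min_{x\in F_i}\tau_i(x)\qquad\text{and}\qquad t=\liminf_i t_i.
\]
Infinitely many $t_i$ are finite, and these satisfy the ACC by (F1). Hence $t<\infty$, and only finitely many $t_i$ are smaller than $t$. Discarding finitely many terms gives (a).

We claim that $t_i=t$ for infinitely many $i$. If not, we may assume that $t_i>t$ for all $i$. Choose $s>t$ such that $\tau_1$ takes no value in the interval $(t,s)$. If $\tau_i$ takes no value in $(t,s)$, then $t_i\geq s$. Lemma~\ref{lem:negativity}, applied to \eqref{eq:tchain} with parameter $s$, then gives $\tau_{i+1}\geq s$ on $F_i^+$. Elsewhere $\tau_{i+1}=\tau_i$, so $\tau_{i+1}$ takes no value in $(t,s)$ either. By induction $t_i\geq s$ for all $i$, which contradicts the definition of $t$.

When $t_i=t$, the centre of a divisor computing $t_i$ satisfies (b). This also shows that $t$ is rational in the rational case.
\end{proof}

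\section{Special termination}\label{sec:special}

We now prove special termination in the form of a descent statement. For usual pairs which are log canonical everywhere, this is due to Hu and Huang \cite[Propositions 3.2 and 4.2]{HH26}, and we follow their argument.

\begin{thm}\label{thm:descent}
Consider a log canonical chain over $T$, and closed sets $\Sigma_i\subseteq X_i$ such that $\Sigma_i$ and $\Sigma_{i+1}$ agree on $X_i\setminus F_i$. Assume that for infinitely many $i$ the set $F_i$ meets a log canonical centre contained in $\Sigma_i$. Then there exist:
\begin{enumerate}[\rm(a)]
\item a log canonical centre $V_1\subseteq X_1$ whose successive strict transforms $V_i$ satisfy $V_i\subseteq\Sigma_i$ and $V_i\nsubseteq F_i$ for all $i$;
\item a klt chain over $T$, each of whose terms is a finite cover of some $V_i$, with adjoint divisor $\R$-linearly equivalent to the pullback of $D_i$.
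\end{enumerate}
If the g-pairs of the given chain are rational, or log canonical everywhere, then so are those of the new chain.
\end{thm}

\begin{proof}
\emph{Step 1. The centre.}
By Lemma~\ref{lem:negativity}, divisors centred in $F_i^+$ have positive log discrepancy on $X_{i+1}$. So every log canonical centre of $X_{i+1}$ is the strict transform of one of $X_i$ which is not contained in $F_i$. Thus all centres come from the finitely many centres of $X_1$. By assumption, one of these satisfies (a) and has $V_i\cap F_i\neq\emptyset$ for infinitely many $i$. Choose such a centre of minimal dimension. After discarding finitely many terms,
\begin{equation}\label{eq:minimal}
F_i\text{ meets no log canonical centre properly contained in }V_i.
\end{equation}

\emph{Step 2. Adjunction.}
Fix a divisor $S$ with $A_1(S)=0$ and centre $V_1$. Then $A_i(S)=0$, and $S$ has centre $V_i$ on $X_i$. Let $W_i$ be the normalisation of $V_i$ in the algebraic closure of $\C(V_i)$ in $\C(S)$. Let $\Phi_i\subseteq W_i$ and $\Phi_i^+\subseteq W_{i+1}$ be the preimages of $F_i$ and $F_i^+$. Choose $D_1'\sim_\R D_1$ whose support does not contain $V_1$, using $\Q$-linear equivalence in the rational case. Let $L_i$ be the pullback to $W_i$ of the pushforward of $D_1'$ to $X_i$.

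Applying (F2) to $X_i$, we get a g-pair on a model $S_i$ of $S$, with a contraction $S_i\to W_i$. Then (F3) gives a g-pair $(W_i,B_{W_i}+M_{W_i})$ with adjoint divisor $\R$-linearly equivalent to $L_i$. It is rational, or log canonical, if the g-pair on $X_i$ is. Denote its log discrepancies by $A_i^W$. If $G$ is a prime divisor on $W_i$ whose generic point maps to the log canonical locus of $X_i$, then $A_i^W(G)$ is the threshold of a Cartier divisor on an open subset of $S_i$. By (F1) and (F2),
\begin{equation}\label{eq:acc}
\text{these numbers $A_i^W(G)$ lie in an ACC set independent of $i$.}
\end{equation}

The g-pair on $W_i$ is klt near $\Phi_i$. Indeed, suppose that $A_i^W(G)\leq0$ for a divisor $G$ whose centre meets $\Phi_i$. Take a log resolution $Y\to X_i$ containing $S$, with $\Delta$ as in \eqref{eq:crepant}. By the definition of the thresholds in (F3), the log smooth sub-pair $(S,(\Delta-S)|_S)$ has a non-klt centre mapping onto the centre of $G$. As $X_i$ is log canonical near $F_i$, this non-klt centre is a stratum of $\Delta^{=1}$. Its image in $X_i$ is a log canonical centre which meets $F_i$ and is properly contained in $V_i$. This contradicts \eqref{eq:minimal}.

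\emph{Step 3. Comparison of consecutive terms.}
Let $Z_i'$ be the normalisation of $\theta_i(V_i)$ in $\C(W_i)$. We have birational morphisms over $T$
\begin{equation}\label{eq:Wstep}
W_i\longrightarrow Z_i'\longleftarrow W_{i+1},
\end{equation}
which are isomorphisms outside $\Phi_i$ and $\Phi_i^+$. The divisors $-L_i$ and $L_{i+1}$ are ample over $Z_i'$.

Let $R$ be the divisor of Lemma~\ref{lem:negativity} for the $i$-th step. Since $V_i\nsubseteq F_i$, it pulls back to an effective divisor $R'$ on any common resolution $W'$ of $W_i$ and $W_{i+1}$. The support of $R'$ is the preimage of $\Phi_i$, and $R'$ is the difference of the pullbacks of $L_i$ and $L_{i+1}$. On a common log resolution of $X_i$ and $X_{i+1}$, the two crepant boundaries differ by the pullback of $R$. Hence, on a model of $S$ mapping to $W'$, the two boundaries given by adjunction differ by the pullback of $R'$. It follows that
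\begin{equation}\label{eq:compare}
A_{i+1}^W(G)-A_i^W(G)=\mult_GR'
\end{equation}
for every prime divisor $G$ on $W'$.

Thus the adjoint divisors and the crepant boundaries on $W'$ differ by the same divisor $R'$. The nef parts of the g-pairs on $W_i$ and $W_{i+1}$ therefore agree up to $\R$-linear equivalence ($\Q$-linear in the rational case), and we may take them all equal. Moreover, $A_i^W(G)$ is non-decreasing in $i$, and it increases exactly when $G$ is centred in $\Phi_i$.

\emph{Step 4. The new chain.}
We claim that $\Phi_i^+$ contains no divisor for $i\gg0$. Let $G\subseteq\Phi_i^+$ be a prime divisor on $W_{i+1}$. Then
\[
A_1^W(G)\leq A_i^W(G)<A_{i+1}^W(G)\leq1.
\]
Let $j$ be the first index for which $G$ is centred in $\Phi_j$. The g-pairs on $W_1$ and $W_j$ agree near the generic point of the centre of $G$, so by Step 2 this centre meets the klt locus of $W_1$. Only finitely many divisors with this property have $A_1^W(G)<1$, by \cite[Proposition 2.36]{KM98} applied to a log resolution. For each of them, the numbers $A_{i+1}^W(G)$ at the indices $i$ under consideration increase strictly. They lie in the set \eqref{eq:acc}, because $X_{i+1}$ is log canonical near $F_i^+$. So each $G$ occurs only finitely often, which proves the claim.

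Hence for $i\gg0$ the morphism $W_{i+1}\to Z_i'$ is small, and $B_{W_{i+1}}$ and $L_{i+1}$ are the pushforwards of $B_{W_i}$ and $L_i$. If both maps in \eqref{eq:Wstep} are isomorphisms, then $R'=0$ and so $\Phi_i=\emptyset$. Since $\Phi_i\neq\emptyset$ for infinitely many $i$, infinitely many of the diagrams \eqref{eq:Wstep} are steps. Omitting the isomorphisms gives a chain, which is klt by Step 2.
\end{proof}

\section{Flips over general points}\label{sec:general}

In this section we show that a step cannot be confined to a general fibre. The proof combines the level sets of minimal log discrepancies used by Shokurov \cite{Sho04} with the topological triviality used by Wi\'sniewski \cite{Wis91} for families of smooth varieties.

\begin{prop}\label{prop:rigid}
Let $(X,B+M)$ be a g-pair and $f\colon X\to T$ a surjective morphism with $\dim T>0$. There is a dense open set $T^\circ\subseteq T$ with the following property. Let $t\in T^\circ$, and consider a step over $T$ whose source is isomorphic to $(X,B+M)$ over a neighbourhood of $t$ and is klt near $F$. Then $t$ is not an isolated point of the image of $F$ in $T$.
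\end{prop}

\begin{proof}
For $c\in\R$, let $\Lambda_c\subseteq X$ be the closure of the set of closed points $x$ of the klt locus with $\mld(x)\leq c$. There are finitely many such sets. By \cite{Ver76}, there is a smooth dense open set $T^\circ$ over which each $\Lambda_c\to T$ is a topological fibre bundle, possibly empty.

Suppose that the property fails. After replacing $T$ by a neighbourhood of $t$, we have a step $X\to Z\leftarrow X^+$ with $\emptyset\neq F\subseteq f^{-1}(t)$. Choose a subvariety $V\subseteq F$ for which $a=\mld(V)$ is minimal, and put
\[
e=\dim V\qquad\text{and}\qquad\Lambda=\Lambda_{a+e}.
\]
Then $V\subseteq\Lambda$ by \eqref{eq:generic}. As $\Lambda\to T$ is a fibre bundle near $t$, the set $\Lambda\setminus F$ is dense in $\Lambda$. Let $\Lambda^+$ be its closure in $X^+$. Then $\Lambda$ and $\Lambda^+$ have the same image $\Lambda_Z$ in $Z$.

By Lemma~\ref{lem:negativity}, the g-pair on $X^+$ is klt near $F^+$, and $\mld(V^+)>a$ for every subvariety $V^+\subseteq F^+$. By Lemma~\ref{lem:mld}(a) on $X^+$, every closed point of $F'=\Lambda^+\cap F^+$ has minimal log discrepancy at most $a+e$. Applying \eqref{eq:generic} to the components of $F'$, we get
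\begin{equation}\label{eq:small}
\dim F'<e.
\end{equation}
The set $F'$ maps onto $C'=\Lambda_Z\cap C$, which contains $\theta(V)$. Hence $j=\dim\theta(V)$ is smaller than $e$.

Now restrict all spaces to a small ball around $t$ over which $\Lambda$ is topologically trivial, and let $s\neq t$ be a point of this ball. We use homology with real coefficients. The inclusion of the fibre $\Lambda_s$ in $\Lambda$ is a homotopy equivalence, so some class $\gamma\in H_{2e}(\Lambda_s)$ maps to $[V]$. The fibre $\Lambda_s$ is also contained in $\Lambda^+$; let $\gamma^+\in H_{2e}(\Lambda^+)$ be the image of $\gamma$.

The image of $\gamma^+$ in $H_{2e}(\Lambda_Z)$ is $\theta_*[V]$, which is zero because $j<e$. The proper map $\Lambda^+\to\Lambda_Z$ is an isomorphism outside $F'$ and $C'$, and $H_{2e}(F')=0$ by \eqref{eq:small}. So the composite
\[
H_{2e}(\Lambda^+)\longrightarrow H_{2e}(\Lambda^+,F')\simeq H_{2e}(\Lambda_Z,C')
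\]
is injective. It factors through $H_{2e}(\Lambda_Z)$, and we conclude that $\gamma^+=0$.

Let $H$ be an ample divisor on $Z$. The cohomology classes
\[
\xi=(\theta^*H)^j\cdot(-D)^{e-j}\qquad\text{and}\qquad\xi^+=\big((\theta^+)^*H\big)^j\cdot(-D^+)^{e-j}
\]
agree on $\Lambda_s$. Hence $\xi\cdot[V]=\xi^+\cdot\gamma^+=0$. On the other hand, $\xi\cdot[V]$ is a positive multiple of the degree of $-D$ on a general fibre of $V\to\theta(V)$. This degree is positive because $-D$ is $\theta$-ample, a contradiction.
\end{proof}

\begin{thm}\label{thm:fibres}
Assume $\Term_d$. Then there is no log canonical chain over a projective variety $T$ in which all fibres of all the morphisms $f_i\colon X_i\to T$ have dimension at most $d$. For rational chains, $\Term_d$ is needed only for rational g-pairs.
\end{thm}

\begin{proof}
Take such a chain of minimal dimension, and replace $T$ by the common image of the $f_i$. A chain produced from it by Theorem~\ref{thm:descent} would have smaller dimension. Its fibres over $T$ would again have dimension at most $d$, since its terms are finite over the $X_i$. So Theorem~\ref{thm:descent} cannot apply, either to our chain or to a chain \eqref{eq:tchain} obtained from it.

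Taking $\Sigma_i=X_i$, we see that the chain is klt after discarding finitely many terms. If $T$ is a point, then $\dim X_i\leq d$, contradicting Lemma~\ref{lem:lift}(a). Hence $\dim T>0$.

Let $H$ be an effective Cartier divisor on $T$. Then $N_i=f_i^*H$ and $P_i=0$ define an auxiliary boundary with support $f_i^{-1}(\Supp H)$. If $f_i(F_i)$ met $\Supp H$ for infinitely many $i$, then Proposition~\ref{prop:threshold} would allow us to apply Theorem~\ref{thm:descent}. Therefore
\begin{equation}\label{eq:escape}
\text{every proper closed subset of $T$ meets $f_i(F_i)$ for only finitely many $i$.}
\end{equation}
Applying this to an ample divisor and discarding finitely many terms, we may assume that all the sets $f_i(F_i)$ are finite.

Let $T^\circ$ be given by Proposition~\ref{prop:rigid} for $X_1\to T$. By \eqref{eq:escape}, some point $t\in T^\circ$ lies in some $f_i(F_i)$. Take the least $i$ with $t\in f_i(F_i)$. The g-pairs on $X_1$ and $X_i$ are then isomorphic over a neighbourhood of $t$, and the $i$-th step contradicts Proposition~\ref{prop:rigid}.

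All these constructions preserve rationality, which gives the last statement.
\end{proof}

\section{Proof of the main result}

It remains to bound the fibres along an MMP in terms of its first g-pair.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Suppose that there is an infinite MMP over $T$ starting from $X_1=X$. In case (a), let $\Sigma_i$ be the support of the auxiliary boundary given by the Nakayama--Zariski decomposition, as in Section~\ref{subsec:NZ}. In case (b), put $\Sigma_i=X_i$.

We claim that the fibres of $\Sigma_i\to T$ have dimension at most $d$. Let $V$ be a component of such a fibre; in both cases $V\neq X_i$. By Lemma~\ref{lem:mld}(b), there is a divisor $E$ with centre $V$ and $A_i(E)\leq n-\dim V$. Its centre on $X_1$ lies in a fibre of $f$. In case (a) we also have $\sigma_E(D_1)\geq\sigma_E(D_i)>0$, by \eqref{eq:sigma} and because $V\subseteq\Sigma_i$. The hypothesis therefore gives
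\[
n-d-1<A_1(E)\leq A_i(E)\leq n-\dim V,
\]
so $\dim V\leq d$.

In case (b) the claim contradicts Theorem~\ref{thm:fibres}. In case (a) we have $F_i\subseteq\Sigma_i$ for all $i$. Proposition~\ref{prop:threshold} and Theorem~\ref{thm:descent} then give a klt chain over $T$ whose terms are finite over subvarieties of the $\Sigma_i$, and which is rational if $(X,B+M)$ is. By the claim its fibres over $T$ have dimension at most $d$, which again contradicts Theorem~\ref{thm:fibres}.

The unconditional cases follow from \cite[Theorem 1.2]{CT23} and \cite[Theorem 1.1]{OAI26b}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:smooth}]
Let $n=\dim X$. Since $X$ is smooth, a divisor centred in the intersection of $\sB_-(K_X)$ with a fibre has log discrepancy at least $n-4$. If $K_X$ is pseudoeffective, then $X$ has a minimal model by \cite{OAI26a}, and Theorem~\ref{thm:B}(a) applies with $d=4$. Otherwise Theorem~\ref{thm:B}(b) applies, unless $f$ is constant; in that case $n\leq4$ and we use \cite{OAI26b}. Finally, negative extremal rays are spanned by rational curves. So if $T$ contains none, every $K_X$-MMP is an MMP over $T$.
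\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Suppose that there is an infinite MMP starting from $X_1=X$. The g-pairs in it are log canonical and the divisors $D_i$ are big. By Lemma~\ref{lem:lift}(b), no tail of the MMP is a klt chain. So Theorem~\ref{thm:descent} applies with $\Sigma_i=X_i$ and $T$ a point. We get centres $V_i$ and a klt chain of log canonical g-pairs of dimension $\dim V_1$. By Lemma~\ref{lem:lift}(a), we have $\dim V_1>3$, and $\dim V_1>4$ in the rational case. Hence $V_1\nsubseteq\sB_+(D_1)$. Thus $D_1\sim_\R H+G$, with $H$ ample, $G\geq0$ and $V_1\nsubseteq\Supp G$.

Fix $i$. The birational contraction $X_1\dashrightarrow X_i$ is an isomorphism at the generic point of $V_1$. Let $Q$ be an effective ample divisor on $X_i$ not containing $V_i$. Choose an effective Cartier divisor $Q'$ on $X_1$ which dominates the strict transform of $Q$ and does not contain $V_1$. For small $\varepsilon>0$ the divisor $H-\varepsilon Q'$ is ample, so it has an effective representative not containing $V_1$. Pushing forward, we obtain
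\[
D_i\sim_\R\varepsilon Q+G'\qquad\text{with }G'\geq0\text{ and }V_i\nsubseteq\Supp G'.
\]
Hence $D_i|_{V_i}$ is big for every $i$. The adjoint divisors of the new chain are therefore big, contradicting Lemma~\ref{lem:lift}(b).
\end{proof}

\begin{thebibliography}{CHLX23}

\bibitem[Amb99]{Amb99} F.~Ambro, \emph{On minimal log discrepancies}, Math. Res. Lett. \textbf{6} (1999), 573--580.

\bibitem[Bir07]{Bir07} C.~Birkar, \emph{Ascending chain condition for log canonical thresholds and termination of log flips}, Duke Math. J. \textbf{136} (2007), 173--180.

\bibitem[BZ16]{BZ16} C.~Birkar and D.-Q.~Zhang, \emph{Effectivity of Iitaka fibrations and pluricanonical systems of polarized pairs}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{123} (2016), 283--331.

\bibitem[CHLX23]{CHLX23} G.~Chen, J.~Han, J.~Liu and L.~Xie, \emph{Minimal model program for algebraically integrable foliations and generalized pairs}, arXiv:2309.15823.

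\bibitem[CT23]{CT23} G.~Chen and N.~Tsakanikas, \emph{On the termination of flips for log canonical generalized pairs}, Acta Math. Sin. (Engl. Ser.) \textbf{39} (2023), 967--994.

\bibitem[Fil20]{Fil20} S.~Filipazzi, \emph{On a generalized canonical bundle formula and generalized adjunction}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{21} (2020), 1187--1221.

\bibitem[FS23]{FS23} S.~Filipazzi and R.~Svaldi, \emph{On the connectedness principle and dual complexes for generalized pairs}, Forum Math. Sigma \textbf{11} (2023), e33.

\bibitem[Has26]{Has26} K.~Hashizume, \emph{Full termination of MMP for klt pairs with big boundaries}, arXiv:2609.33679.

\bibitem[HH26]{HH26} Z.~Hu and Z.~Huang, \emph{Termination and finiteness of log canonical MMPs with an ample divisor in the boundary}, arXiv:2612.37599.

\bibitem[KM98]{KM98} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Tracts in Math., vol.~134, Cambridge Univ. Press, 1998.

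\bibitem[Lan26]{Lan26} A.~Landi, \emph{Minimal log discrepancies are lower semicontinuous and bounded}, arXiv:2611.30971.

\bibitem[LX25]{LX25} V.~Lazi\'c and Z.~Xie, \emph{Nakayama--Zariski decomposition and the termination of flips}, \'Epijournal G\'eom. Alg\'ebrique \textbf{9} (2025), Article 24.

\bibitem[OAI26a]{OAI26a} OpenAI, \emph{Minimal models and Mori fibre spaces for generalized log canonical $\Q$-pairs}, preprint, 24 September 2026, \texttt{github.com/openai/math}.

\bibitem[OAI26b]{OAI26b} OpenAI, \emph{Termination of generalized log canonical flips on compact K\"ahler fourfolds}, preprint, 5 October 2026, \texttt{github.com/openai/math}.

\bibitem[Sho04]{Sho04} V.~V.~Shokurov, \emph{Letters of a bi-rationalist V. Mld's and termination of log flips}, Proc. Steklov Inst. Math. \textbf{246} (2004), 315--336.

\bibitem[Tra26]{Tra26} P.~Q.~B.~Tran, \emph{Termination of flips for uniruled generalized log canonical pairs with positive dimensional maximal rationally connected fibration}, arXiv:2612.30994.

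\bibitem[Ver76]{Ver76} J.-L.~Verdier, \emph{Stratifications de Whitney et th\'eor\`eme de Bertini--Sard}, Invent. Math. \textbf{36} (1976), 295--312.

\bibitem[Wi\'s91]{Wis91} J.~A.~Wi\'sniewski, \emph{On deformation of nef values}, Duke Math. J. \textbf{64} (1991), 325--332.

\end{thebibliography}

\end{document}
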